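\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\frC{\mathfrak C}
\newcommand\frg{\mathfrak g}
\newcommand\frh{\mathfrak h}
\newcommand\frm{\mathfrak m}
\newcommand\frs{\mathfrak s}
\newcommand\frt{\mathfrak t}
\newcommand\frz{\mathfrak z}
\newcommand\so{\mathfrak{so}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\ot{\otimes}
\newcommand\e{\epsilon}
\newcommand\ip[1]{\langle #1\rangle}
\DeclareMathOperator\res{res}
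\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Pf{Pf}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\diag{diag}

\title{Functions on commuting schemes beyond pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a complex reductive group, the ring of invariant functions on the scheme of commuting pairs is known to be reduced. For every simple adjoint group, we determine exactly the integers $d$ for which this remains true of commuting $d$-tuples. We do the same for simple Lie algebras, apart from triples in $E_6$ and $E_7$. In particular, Chevalley restriction holds for commuting triples in all classical Lie algebras. On the other hand, the Chen--Ng\^o conjecture is false in every type other than $A$ and $C$, and it fails already for triples in $G_2$, $F_4$ and $E_8$.
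\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how far the reducedness theorem of Li, Nadler and Yun \cite{LNY} extends from two commuting elements to any number of them. Its main results are (i) a complete answer for adjoint groups, in Theorem~\ref{thm:group}; and (ii) an answer for Lie algebras in all but two cases, in Theorem~\ref{thm:lie}. We state them first, then compare them with earlier work and outline the proofs.

\subsection{Background}

Let $G$ be a connected reductive group over $\CC$, with Lie algebra $\frg$, Cartan subalgebra $\frt$ and Weyl group $W$. Let $\frC^d_G\subset G^d$ and $\frC^d_\frg\subset\frg^d$ be the closed subschemes defined by $g_ig_j=g_jg_i$ and by $[X_i,X_j]=0$. Set
\[
R_d(G)=\cO(\frC^d_G)^G,\qquad R_d(\frg)=\cO(\frC^d_\frg)^G .
\]
The inclusion $\frt^d\subset\frC^d_\frg$ gives the Chevalley restriction map
\[
\res\colon R_d(\frg)\longrightarrow\cO(\frt^d)^W .
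\]

Assuming a universal form of Bezrukavnikov's equivalence, Li, Nadler and Yun proved that $R_2(G)$ is reduced and that $\res$ is an isomorphism for $d=2$. Sempliner and Yang \cite[Theorem 1.2]{SY} have since shown unconditionally that $\frC^2_G$ and $\frC^2_\frg$ are normal and Cohen--Macaulay. Together with Joseph's theorem \cite{Jos} that $\res$ is surjective for $d=2$, this settles the case of pairs. Reducedness for general $d$ is raised as a question in \cite{LNY}, and Chen and Ng\^o \cite{CN1} conjectured that $\res$ is always an isomorphism.

\subsection{Main results}

We regard $B_2$ as $C_2$ and $D_3$ as $A_3$.

\begin{theorem}[See Section~\ref{ss:group}]\label{thm:group}
Let $G$ be simple of adjoint type, and define $d(G)$ by the table
\[
\begin{array}{l|c}
\text{type of }G&d(G)\\ \hline
A_n,\quad C_n\ (n\le6)&\infty\\
D_4&4\\
B_n\ (n\ge3),\quad C_n\ (n\ge7),\quad D_n\ (n\ge5)&3\\
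G_2,\ F_4,\ E_6,\ E_7,\ E_8&2
\end{array}
\]
Then $R_d(G)$ is normal, hence reduced, for $d\le d(G)$, and it is not reduced for $d>d(G)$. Moreover, $R_3(G)$ is normal for every almost simple group of classical type, adjoint or not.
\end{theorem}

\begin{theorem}[See Section~\ref{ss:lie}]\label{thm:lie}
Let $\frg$ be simple. Then the following table holds.
\[
\begin{array}{l|c|c}
\text{type of }\frg&\res\text{ is an isomorphism}&R_d(\frg)\text{ is not reduced}\\ \hline
A_n,\quad C_n&\text{all }d&\text{never}\\
D_4,\ D_5,\ D_6&d\le4&d\ge5\\
B_n\ (n\ge3),\quad D_n\ (n\ge7)&d\le3&d\ge4\\
G_2,\ F_4,\ E_8&d\le2&d\ge3\\
E_6,\ E_7&d\le2&d\ge4
\end{array}
\]
\end{theorem}

Theorem~\ref{thm:lie} falls short of a full classification in two cases: we do not know whether $R_3(\mathfrak e_6)$ and $R_3(\mathfrak e_7)$ are reduced.

\begin{remark}[Earlier work]
The entries $d\le2$ are the results on pairs recalled above. The first row of Theorem~\ref{thm:lie} is due to Vaccarino \cite{Vac} and Domokos \cite{Dom} in type $A$, and to Chen and Ng\^o \cite{CN2} in type $C$. We use these results as stated. For the restriction map on the reduced commuting variety, see Hunziker \cite{Hun} and Katz \cite{Katz}.

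The main theorem of Song, Xia and Xu \cite{SXX} asserts that $\res$ is an isomorphism for $\so_N$ and all $d$. Theorem~\ref{thm:lie} contradicts this for every $N\ge7$. Their argument rests on a degree bound for the square root of a determinant, which reads $P_{r+1}=0$ in the notation of Section~\ref{s:orth}. That bound fails for $N=7$, $d=4$. We borrow their square root and their reduction to the degree bound, and we reprove what we use.

Non-Cartan invariants were known when some variables are odd. Cachazo, Douglas, Seiberg and Witten \cite{CDSW} conjectured that, for two odd supercommuting variables, the quadratic invariant has nilpotency order equal to the dual Coxeter number. See Witten \cite{Wit} for $\so_N$, Etingof and Kac \cite{EK} for $G_2$, and Cederwall and Ferretti \cite{CF} for the other exceptional types. Our nilpotents for $G_2$, $B_3$ and $D_4$ correspond under Schur--Weyl duality to the top power of that invariant, and Section~\ref{s:abelian} follows the method of \cite{EK}. Also, Chang and Lin \cite{CL,Ch} computed a non-Cartan invariant of degree $8$ in three even and two odd variables in $\so_7$. After polarization, this independently confirms that $\res$ is not injective for $\so_7$ and $d=8$. We have not seen these consequences for ordinary commuting schemes drawn before. To our knowledge, the nilpotents for $d=3$ in $F_4$, $E_8$ and for $d=4$ in $E_6$, $D_7$ are new.
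\end{remark}

\subsection{Idea of the proofs}

For $\so_N$, the Morse lemma reduces the question to the vanishing of one polynomial on the space of quadratic forms in $d$ variables. A Pfaffian identity shows that this polynomial vanishes on forms of rank at most $3$, and does so to second order when $N$ is even.

For $F_4$, $E_6$ and $E_8$, we restrict invariants to a Levi subalgebra of semisimple rank one and extract the coefficient of the cubic form $\ip{[\xi_1,\xi_2],\xi_3}$ on $\fsl_2$. For an invariant in the commutator ideal, this coefficient is constrained by the scarcity of $W$-invariants of low degree. We write down invariants of degrees $9$, $12$ and $15$ that vanish on $\frt^d$ and violate the constraints.

Luna's slice theorem carries the results to larger Lie algebras and to groups.

\subsection{Conventions}

We work over $\CC$ and write $r=\dim\frt$. For simple $\frg$, the invariant form $\ip{\ ,\ }$ is normalized so that long roots have $|\alpha|^2=2$. It identifies $\frg$ and $\frt$ with their duals. We write $I\subset\cO(\frg^d)$ for the ideal of $\frC^d_\frg$. The group $\mathrm{GL}_d$ acts on $\frg^d$, commutes with $G$ and preserves $I$.

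\section{Reductions}

In this section we collect the standard facts used to pass between different groups and different values of $d$.

\subsection{Elementary properties}

\begin{lemma}\label{l:elem}
\begin{enumerate}
\item The kernel of $\res$ is the nilradical of $R_d(\frg)$.
\item The rings $R_d(\frg)$ and $R_d(G)$ embed in $R_{d+1}(\frg)$ and $R_{d+1}(G)$.
\item We have $R_d(\frg\oplus\frg')=R_d(\frg)\ot R_d(\frg')$, compatibly with $\res$.
\end{enumerate}
\end{lemma}

\begin{proof}
A commuting tuple lies in a Borel subalgebra, so its orbit closure meets $\frt^d$. Hence an invariant vanishing on $\frt^d$ vanishes at every closed point, which gives (1). For (2), the map forgetting the last entry has an equivariant section. Part (3) is clear.
\end{proof}

\subsection{Slices}

By Richardson \cite{Ric}, the closed orbits in $\frC^d_G$ and $\frC^d_\frg$ are those of tuples of semisimple elements.

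\begin{lemma}\label{l:slice}
Let $s$ be a commuting $d$-tuple of semisimple elements of $G$ (resp.\ of $\frg$), with centralizer $H\subset G$. The completed local ring of $R_d(G)$ (resp.\ of $R_d(\frg)$) at $s$ is isomorphic to the completion at the origin of the graded ring $R_d(\frh)^{H/H^\circ}$.
\end{lemma}

\begin{proof}
We treat the group; the Lie algebra case is the same, with translations in place of exponentials. Write $\frg=\frh\oplus\frm$, where $\frm$ is the sum of the nontrivial joint eigenspaces of $s$. The Koszul complex
\[
0\to\frm\to\frm^d\to\frm^{\binom d2}
\]
of the operators $\mathrm{Ad}(s_i)-1$ is exact. The image of $\frm$ is the tangent space to the orbit of $s$, and it meets $T_sH^d=\frh^d$ trivially. So we may choose a Luna slice $S\subset G^d$ at $s$ that contains $H^d$ near $s$. By \cite{Luna}, the ring in question is the ring of $H$-invariants in the completed local ring of $S\cap\frC^d_G$ at $s$.

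The $\frm$-components of the functions $\log(g_ig_jg_i^{-1}g_j^{-1})$ vanish on $H^d$. By exactness, their differentials cut out $\frh^d$ in $T_sS$. They therefore generate the ideal of $H^d$ in $\widehat\cO_{S,s}$. Thus $S\cap\frC^d_G$ and $\frC^d_H$ have the same completion at $s$. Since the $s_i$ are central in $H$, the map $(Y_i)\mapsto(s_ie^{Y_i})$ identifies this completion $H$-equivariantly with that of $\frC^d_\frh$ at $0$.
\end{proof}

\begin{cor}\label{c:slice}
\begin{enumerate}
\item If $R_d(\frh_1)$ is not reduced for a simple factor $\frh_1$ of a Levi subalgebra of $\frg$, then $R_d(\frg)$ is not reduced.
\item Let $s\in\frC^d_G$ be a tuple of semisimple elements. If $\frg^s$ has a simple factor $\frh_1$ without outer automorphisms such that $R_d(\frh_1)$ is not reduced, then $R_d(G)$ is not reduced.
\item If $\res$ is an isomorphism for all simple factors of all such $\frg^s$, then $R_d(G)$ is normal.
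\end{enumerate}
\end{cor}

\begin{proof}
Reducedness and normality can be tested on completed local rings, and a graded ring embeds in its completion. A Levi subgroup is connected and is the centralizer of a point of $\frt^d$, which gives (1). For (2), take a nonzero homogeneous nilpotent of $R_d(\frh_1)$. It is fixed by $\Aut(\frh_1)$. The sum of its copies over all factors of $\frg^s$ isomorphic to $\frh_1$ is then a nonzero $H$-invariant nilpotent. Part (3) holds because invariants of a finite group in a normal domain are normal.
\end{proof}

\section{Nilpotents from abelian ideals}\label{s:abelian}

The goal of this section is the following statement.

\subsection{Statement and reformulation}

\begin{theorem}\label{thm:abelian}
Let $\frg$ be of type $G_2$, $B_3$ or $D_4$, and let $k=r+1$. Then $R_k(\frg)$ is not reduced.
\end{theorem}

Call a tensor in $\frg^{\ot n}$ \emph{bracket-free} if it is killed by taking the Lie bracket of any two tensor factors. Let $K_n$ be the $S_n$-module of $G$-invariant bracket-free tensors. By the definition of $I$, it is dual to the multilinear part of $R_n(\frg)$.

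By Schur--Weyl duality, the degree $n$ part of $R_d(\frg)$ contains the Schur module $S_\lambda\CC^d$ as many times as $K_n$ contains the irreducible module $[\lambda]$. By Cauchy's formula, only partitions with at most $r$ rows occur in $\cO(\frt^d)$. By Lemma~\ref{l:elem}(1), it therefore suffices to show that $K_{2k}$ contains $[2^k]$.

Let $\cA_j\subset\Lambda^j\frg$ be the space of alternating bracket-free tensors. It is defined over the compact real form, so the invariant form is nondegenerate on it. We use the following theorem of Kostant \cite{Ko1,Ko2}; see also \cite[\S2]{EK}. The space $\cA_j$ is spanned by the $p_1\wedge\dots\wedge p_j$ with commuting $p_i$. It has one irreducible summand for each $j$-dimensional abelian ideal of a Borel subalgebra, with highest weight the sum of the roots of that ideal. Distinct ideals, of any dimensions, give non-isomorphic summands.

\subsection{Proof of Theorem~\ref{thm:abelian}}

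It is enough to find a nonzero element of $K_{2k}$ lying in $\Lambda^k\frg\ot\Lambda^k\frg$. Indeed, by Pieri's rule, $K_{2k}$ then contains some $[2^j1^{2k-2j}]$. If $j<k$, then $K_{2k}$ also meets $\Lambda^{k+1}\frg\ot\Lambda^{k-1}\frg$ nontrivially. This is impossible because $(\cA_{k+1}\ot\cA_{k-1})^G=0$.

Let $\Gamma=\Aut(\frg)$. Bracketing the two middle factors gives a map
\[
\beta\colon(\cA_k\ot\cA_k)^\Gamma\longrightarrow(\cA_{k-1}\ot\frg\ot\cA_{k-1})^\Gamma .
\]
Its kernel lies in $K_{2k}$, so we must show that $\beta$ is not injective.

The action map $\frg\ot\cA_{k-1}\to\cA_{k-1}$ is surjective, and its composition with $\beta$ is zero. To see the latter, let $z$ be the last factor of the first $\cA_k$, and let $p_1\wedge\dots\wedge p_k$ lie in the second, with the $p_i$ commuting. The composition produces the alternation in the $p_i$ of
\[
\sum_{j\ge2}p_2\ot\dots\ot[[z,p_1],p_j]\ot\dots\ot p_k .
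\]
The $j$-th term is symmetric in $p_1$ and $p_j$, so the alternation vanishes. Hence $\beta$ has a kernel provided that
\begin{equation}\label{eq:count}
\dim\End_\Gamma(\cA_k)>\dim\Hom_\Gamma(\cA_{k-1},\frg\ot\cA_{k-1})-\dim\End_\Gamma(\cA_{k-1}).
\end{equation}

The highest weights are read off from the top of the root poset. In the table, $\omega_1$ is the short dominant root of $G_2$, and the other rows use the standard orthonormal coordinates.
\[
\begin{array}{c|l|l}
&\cA_{k-1}&\cA_k\\ \hline
G_2&3\omega_1&4\omega_1\\
B_3&(3,1,1),\ (2,2,2)&(4,1,0),\ (3,2,2)\\
D_4&(4,1,1,0),\ (3,2,2,\pm1)&(4,2,2,0),\ (5,1,0,0),\ (3,3,2,\pm2)
\end{array}
\]
No two highest weights of $\cA_{k-1}$ differ by a root, so $\Hom_G(V_\mu,\frg\ot V_\lambda)=0$ for distinct summands. By \cite{PRV}, taking the coefficient of the highest weight vector identifies $\Hom_G(V_\lambda,\frg\ot V_\lambda)$ with the subspace $\frz_\lambda\subset\frt$ killed by the simple roots orthogonal to $\lambda$. This identification respects diagram automorphisms.

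For $G_2$, \eqref{eq:count} reads $1>1-1$. For $B_3$, the spaces $\frz_\lambda$ have dimensions $2$ and $1$, and it reads $2>3-2$. For $D_4$, the group $\Gamma$ has two orbits on the summands of $\cA_5$ and one on those of $\cA_4$. For $\lambda=(4,1,1,0)$ we have $\frz_\lambda=\{h_2=h_3\}$, and the stabilizer of $\lambda$ acts by $h_4\mapsto-h_4$. So \eqref{eq:count} reads $2>2-1$. \qed

\section{Orthogonal Lie algebras}\label{s:orth}

In this section $\frg=\so_N$ and $r=\lfloor N/2\rfloor$. We reduce Chevalley restriction to a single identity and then decide when that identity holds.

\subsection{Reduction to one identity}

Let $X=(X_1,\dots,X_d)$ be the universal commuting skew-symmetric matrices, with entries in $\cO(\frC^d_\frg)$. Inside $\CC[x_1,\dots,x_d]$, let $A^-$ be the odd polynomials and $A^+$ the even polynomials without constant term. The matrix $a(X)$ is symmetric for $a\in A^+$ and skew-symmetric for $a\in A^-$. Following \cite{SXX}, for $a\in A^+$ and a formal variable $s$, set
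\[
P(sa)=\det(1+s\,a(X))^{1/2}=\sum_{k\ge0}s^kP_k(a),\qquad P_0=1 .
\]
Each $P_k$ is homogeneous of degree $k$ in $a$. We use the same symbol for its polarization $\Sym^kA^+\to R_d(\frg)$.

\begin{prop}\label{p:one}
Let $q_0=x_1^2+\dots+x_d^2$. If $P_{r+1}(q_0)=0$, then $\res$ is an isomorphism. Otherwise $P_{r+1}(q_0)$ is a nonzero nilpotent.
\end{prop}

\begin{proof}
On $\frt^d$, the joint eigenvalues of $X$ are $\pm v_1,\dots,\pm v_r\in\CC^d$, together with $0$ if $N$ is odd. Thus
\begin{equation}\label{eq:resP}
\res P(sa)=\prod_{i=1}^r(1+s\,a(v_i)).
\end{equation}
So $\res P_{r+1}=0$, which proves the second assertion. From now on assume that $P_{r+1}(q_0)=0$.

\emph{Step 1: $P_k=0$ for all $k>r$.} Suppose $a\in A^+$ has nondegenerate quadratic part $\sum\ell_i^2$. Then $a=\sum y_i^2$ for odd power series $y_1,\dots,y_d$. Indeed, start with $y_i=\ell_i$. If the lowest term of $a-\sum y_i^2$ is written as $2\sum\ell_iu_i$, replace $y_i$ by $y_i+u_i$, and repeat.

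The $y_i(X)$ are commuting skew-symmetric matrices over the completion of $\cO(\frC^d_\frg)$. So $X_i\mapsto y_i(X)$ defines a homomorphism to this completion, and it sends $P_{r+1}(q_0)$ to $P_{r+1}(a)$. Hence $P_{r+1}(a)=0$. Such $a$ are dense among the elements of $A^+$ of any bounded degree, so $P_{r+1}=0$. Next, we have
\begin{equation}\label{eq:mult}
P(sa)P(tb)=P(sa+tb+st\,ab).
\end{equation}
The coefficient of $s^kt$ gives
\[
P_k(a)P_1(b)=(k+1)P_{k+1}(a,\dots,a,b)+kP_k(a,\dots,a,ab).
\]
Thus $P_k=0$ implies $P_{k+1}=0$.

\emph{Step 2: the invariants of $\mathrm O_N$.} Let $R^+\subset R_d(\frg)$ be the ring of $\mathrm O_N$-invariants. It is generated by traces of words in the $X_i$ \cite{Pro}, hence by the elements $P_1(a)=\frac12\tr a(X)$. By \eqref{eq:mult}, the images of the $P_k$ span a subalgebra, so they span $R^+$. By Step~1, the first map in
\[
\bigoplus_{k\le r}\Sym^kA^+\longrightarrow R^+\xrightarrow{\ \res\ }\cO(\frt^d)^{\{\pm1\}^r\rtimes S_r}=\Sym^r(\CC\oplus A^+)
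\]
is surjective. The composition is bijective by \eqref{eq:resP}, so both maps are bijective. If $N$ is odd, then $R^+=R_d(\frg)$ and we are done.

\emph{Step 3: Pfaffians.} If $N=2r$, then $R_d(\frg)=R^+\oplus R^-$, where $\mathrm O_N$ acts on $R^-$ by the determinant. The $\mathrm{SO}_N$-invariants of matrices are generated by traces of words and by polarized Pfaffians of the skew parts of words \cite{ATZ}. So $R^-$ is generated over $R^+$ by the $\Pf y(X)$ with $y\in A^-$. Apply the identity $\Pf(bYb)=\det(b)\Pf(Y)$ to the symmetric matrix $b=(1+s\,a(X))^{1/2}$. It gives
\[
P(sa)\Pf y(X)=\Pf\big((y+s\,ay)(X)\big).
\]
Hence the polarized Pfaffian $\Sym^rA^-\to R^-$ is surjective. Its composition with $\res$ is, up to a nonzero constant, the polarization of $y\mapsto\prod y(v_i)$. This is an isomorphism onto the symmetric polynomials that are odd in each $v_i$, which form the remaining summand of $\cO(\frt^d)^W$.
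\end{proof}

\subsection{A Pfaffian identity}

\begin{theorem}\label{thm:orth}
For $\frg=\so_N$, the map $\res$ is an isomorphism if $d\le3$, and also if $d=4$ and $N\le12$ is even. The ring $R_4(\so_{14})$ is not reduced.
\end{theorem}

\begin{proof}
Regard $f(q)=P_{r+1}(q)$ as a vector-valued polynomial of degree $r+1$ on the space of quadratic forms in $d$ variables.

A form of rank at most $3$ can be written $q=xy-z^2$ with $x,y,z$ linear. We use the same letters for their values at $X$. The $2N\times2N$ matrix
\[
M=\begin{pmatrix}sx&1+sz\\-1+sz&sy\end{pmatrix}
\]
is skew-symmetric. Its blocks commute, so $\det M=\det(1+s^2q)$. A power series with constant term $1$ has a unique square root with constant term $1$. Hence
\[
\Pf M=\pm P(s^2q).
\]
The left side has degree at most $N<2r+2$ in $s$, so $f(q)=0$. By Proposition~\ref{p:one}, this settles $d\le3$.

Now let $N=2r$. The entries of $\Pf(M)M^{-1}$ are, up to sign, Pfaffians of size $2N-2$. They have degree at most $N-1$ in $s$. The two off-diagonal blocks of $M^{-1}$ differ by $2(1+s^2q)^{-1}$. Therefore, for any quadratic form $q'$,
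\[
\frac{d}{dt}\Big|_{t=0}P\big(s^2(q+tq')\big)=\frac{s^2}2\tr\big(q'\,P(s^2q)(1+s^2q)^{-1}\big)
\]
has degree at most $N+1<2r+2$ in $s$. So all first derivatives of $f$ vanish on forms of rank at most $3$. For $d=4$ these forms make up the irreducible hypersurface $\det q=0$. Thus $f$ is divisible by $(\det q)^2$, which has degree $8$. If $r\le6$, this forces $f=0$.

Finally, let $d=4$. By Theorem~\ref{thm:abelian} and Proposition~\ref{p:one}, we have $P_4(q_0)\ne0$ for $\so_7$. Under restriction from $\so_{14}$ to $\so_7\oplus\so_7$, the element $P_8(q_0)$ maps to $\sum_iP_i(q_0)\ot P_{8-i}(q_0)$. The terms have distinct bidegrees, and the middle one is nonzero. So $P_8(q_0)\ne0$ for $\so_{14}$, and Proposition~\ref{p:one} applies.
\end{proof}

\section{Exceptional Lie algebras}\label{s:exc}

In this section we prove the following theorem. Throughout, $G$ is simply-connected and $d\in\{3,4\}$.

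\subsection{The cubic term along a root}

\begin{theorem}\label{thm:exc}
The rings $R_3(\mathfrak f_4)$, $R_3(\mathfrak e_8)$ and $R_4(\mathfrak e_6)$ contain nonzero nilpotents of degrees $9$, $15$ and $12$, respectively.
\end{theorem}

For a root $\alpha$, let $\frs_\alpha\cong\fsl_2$ be the corresponding subalgebra, and let $\frt_\alpha=\alpha^\perp\subset\frt$. Let $F\in\cO(\frg^d)^G$ and $x\in\frt_\alpha^d$. The function $\xi\mapsto F(x+\xi)$ on $\frs_\alpha^d$ is $\frs_\alpha$-invariant. For distinct $i,j,k$, its cubic term that is linear in each of $\xi_i,\xi_j,\xi_k$ therefore has the form
\[
\delta^{ijk}_\alpha F(x)\cdot\ip{[\xi_i,\xi_j],\xi_k}.
\]
For $d=3$, put $\delta_\alpha=\delta_\alpha^{123}$. For $d=4$, introduce variables $\eta_1,\dots,\eta_4$ and put
\[
\delta_\alpha=-\eta_1\delta_\alpha^{234}+\eta_2\delta_\alpha^{134}-\eta_3\delta_\alpha^{124}+\eta_4\delta_\alpha^{123},\qquad y=\sum_l\eta_lx_l .
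\]
Let $\mathrm{SL}_4$ act on $\eta$ so that $y$ is invariant. Up to a constant, $\delta_\alpha$ is the determinant of the matrix of derivatives $\partial/\partial\xi_i^a$, bordered by $\eta$ if $d=4$, evaluated at $\xi=0$. So $\delta_\alpha$ commutes with $\mathrm{SL}_d$.

\begin{lemma}\label{l:ideal}
Let $F\in I$ be homogeneous of degree $pd$ and invariant under $G\times\mathrm{SL}_d$.
\begin{enumerate}
\item If $d=3$, there is a $W$-invariant polynomial $T$ of bidegree $(2,p-1)$ on $\frt\times\Lambda^3\frt$ such that, for every root $\alpha$,
\[
\delta_\alpha F(x)=|\alpha|^{-2}\,T(\alpha,x_1\wedge x_2\wedge x_3).
\]
\item If $d=4$, $p=3$ and $\big((\Lambda^2\frt)^{\ot3}\ot\frt\big)^W=0$, then $\delta_\alpha F=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By reductivity, $F=\sum_{i<j}\ip{[X_i,X_j],C_{ij}(X)}$ for a polynomial map
\[
(C_{ij})\colon\frg\ot\CC^d\to\frg\ot\Lambda^2(\CC^d)^*
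\]
of degree $pd-2$ that is equivariant for $G\times\mathrm{SL}_d$. Its restriction $(c_{ij})$ to $\frt^d$ has values in $\frt\ot\Lambda^2(\CC^d)^*$ and is $W$-equivariant.

At $X=x+\xi$ we have $[X_i,X_j]=[\xi_i,\xi_j]$. The derivative of $C_{ij}$ at $x$ in the variable $X_k$ commutes with $\frs_\alpha$. So its component from $\frs_\alpha$ to $\frs_\alpha$ is a scalar, which can be computed on the vector $\alpha\in\frt\cap\frs_\alpha$. Write $\partial_{k,v}$ for the derivative in $x_k$ along $v$. We obtain
\begin{equation}\label{eq:div}
\delta_\alpha^{ijk}F=|\alpha|^{-2}\,\ip{\alpha,\ \partial_{k,\alpha}c_{ij}+\partial_{i,\alpha}c_{jk}+\partial_{j,\alpha}c_{ki}}\quad\text{on }\frt_\alpha^d .
\end{equation}

If $d=3$, the polynomial $\ip{v,\partial_{3,v}c_{12}+\partial_{1,v}c_{23}+\partial_{2,v}c_{31}}$ on $\frt\times\frt^3$ is invariant under $W\times\mathrm{SL}_3$. It is thus a polynomial in $v$ and $x_1\wedge x_2\wedge x_3$, which proves (1).

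In case (2), $c$ has degree $10$. By Cauchy's formula, it is a $W$-invariant in $S_{(3,3,2,2)}\frt\ot\frt$. We will apply (2) only when $\dim\frt=6$, and we include this in the hypothesis. Then
\[
S_{(3,3,2,2)}\frt\subset\Lambda^4\frt\ot\Lambda^4\frt\ot\Lambda^2\frt\cong(\Lambda^2\frt)^{\ot3}
\]
as $W$-modules. So $c=0$, and \eqref{eq:div} gives the claim.
\end{proof}

\subsection{Test invariants}

Let $\Theta\in\cO(G^d)^G$. Take the term of degree $pd$ in the Taylor series of $\Theta(e^{X_1},\dots,e^{X_d})$, and let $\nu_p\in\cO(\frg^d)^G$ be its projection to the $\mathrm{SL}_d$-invariants. For $g_i$ in the root subgroup $\mathrm{SL}_2$ of $\alpha$, expand
\[
\Theta(e^{x_1}g_1,\dots,e^{x_d}g_d)=\sum_{\mu\in\frt_\alpha^d}e^{\sum\ip{\mu_i,x_i}}\,\Theta_\mu(g_1,\dots,g_d).
\]
Let $c_\mu$ be the result of applying $\delta_\alpha$ to $\Theta_\mu(e^{\xi_1},\dots,e^{\xi_d})$. It is a number if $d=3$, and a linear form $\sum c_{\mu,l}\eta_l$ if $d=4$. Write $\Delta_\mu(x)=\det\ip{\mu_i,x_j}$.

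\begin{lemma}\label{l:test}
There is a constant $\kappa>0$, depending only on $p$ and $d$, such that
\[
\delta_\alpha\nu_p=\kappa\sum_\mu c_\mu\Delta_\mu^{p-1}\quad(d=3),\qquad
\delta_\alpha\nu_p=\kappa\sum_{\mu,l}c_{\mu,l}\ip{\mu_l,y}\Delta_\mu^{p-1}\quad(d=4).
\]
In particular, for $p>1$ only linearly independent tuples $\mu$ contribute.
\end{lemma}

\begin{proof}
Put $z_{ij}=\ip{\mu_i,x_j}$. Since $\delta_\alpha$ commutes with $\mathrm{SL}_d$, we must project the monomial $\prod z_{ii}^{p-1}$, or $\eta_lz_{ll}\prod z_{ii}^{p-1}$, to the invariants. We may treat the $z_{ij}$ as independent variables. The invariants with the same degrees in $\eta$ and in each row of $z$ form a line, spanned by $(\det z)^{p-1}$, or by $(\det z)^{p-1}\sum_jz_{lj}\eta_j$. The projection is orthogonal for the standard $\mathrm{SU}_d$-invariant Hermitian product, in which monomials are orthogonal. Our monomial occurs in the spanning invariant with coefficient $1$. So it projects to a positive multiple of that invariant, and the multiple does not depend on $l$.
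\end{proof}

Each $\Theta$ below is linear in the matrix entries of each $g_i$ on a representation $U$. Every nonzero $\frt_\alpha$-weight of $U$ will be a \emph{singlet} or a \emph{doublet}, meaning that its weight space is the $\frs_\alpha$-module $\CC$ or $\CC^2$. If $\mu_i$ is a singlet, then $\Theta_\mu$ does not depend on $g_i$. So $c_\mu\ne0$ requires at least three doublets. We also record that
\begin{equation}\label{eq:tr3}
\tr_{\CC^2}(\xi_1\xi_2\xi_3)=\tfrac14|\alpha|^2\,\ip{[\xi_1,\xi_2],\xi_3}.
\end{equation}

\subsubsection{The function used for $d=3$}\label{sss:tetra}
With $t_a,t^a$ dual bases of $\frg$, set
\[
\Theta(g_1,g_2,g_3)=\sum_{a,b}\tr_U\big(g_1\,t_a\,g_2\,t_b\,g_3\,[t^a,t^b]\big).
\]
This function is cyclically symmetric. To obtain $\Theta_\mu$, insert the projector onto the weight space $U_{\mu_i}$ next to $g_i$. Only the $t_a$ of weight $\mu_1-\mu_2$ and the $t_b$ of weight $\mu_2-\mu_3$ then contribute.

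Suppose the $\mu_i$ are doublets and the $\frt_\alpha$-weight spaces $\frg_{\mu_i-\mu_j}$ are lines. Suppose also that these lines generate an $\fsl_3$ acting on $\bigoplus U_{\mu_i}=\CC^2\ot\CC^3$ through the second factor. The invariant form on this $\fsl_3$ is $m$ times the trace form, where $m=1$ if its roots are long and $m=2$ if they are short. Taking $t_a=E_{12}$ and $t_b=E_{23}$ gives $[t^a,t^b]=-m^{-2}E_{31}$. Hence
\begin{equation}\label{eq:triangle}
\Theta_\mu=-m^{-2}\tr_{\CC^2}(g_1g_2g_3).
\end{equation}

In types $F_4$ and $E_8$ we have $-1\in W$, so invariants of odd degree vanish on $\frt^3$. By Lemma~\ref{l:elem}(1), it suffices to show that $\nu_3\notin I$ for $F_4$ and that $\nu_5\notin I$ for $E_8$.

\subsection{Type $F_4$}

Let $U$ be the $26$-dimensional representation. Let $\kappa\, b_\alpha$ be the value of $\delta_\alpha\nu_3$ at an orthonormal basis of $\frt_\alpha$. By Lemma~\ref{l:test},
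\[
b_\alpha=\sum_\mu c_\mu\det\ip{\mu_i,\mu_j}.
\]
Suppose that $\nu_3\in I$. By Lemma~\ref{l:ideal}(1), $\kappa\, b_\alpha=|\alpha|^{-4}T(\alpha,*\alpha)$, where $*$ is the Hodge star of $\frt$. The quartic $T(v,*v)$ is $W$-invariant. The degrees of $W$ are $2,6,8,12$, so this quartic is a multiple of $|v|^4$. Thus $b_\alpha$ is the same for long and short roots. We show that this is false.

\subsubsection{Long roots}
Under $\frs_\alpha\oplus\mathfrak{sp}_6$, the doublets of $U$ form $\CC^2\ot\CC^6$. Their weights are $\pm\e_1,\pm\e_2,\pm\e_3$, with $|\e_i|^2=\frac12$. There are $48$ independent ordered triples, each with Gram determinant $\frac18$. The differences are short roots of $\mathfrak{sp}_6$, and they have multiplicity one in $\frg$. So \eqref{eq:triangle} applies with $m=2$, and \eqref{eq:tr3} gives $c_\mu=-\frac18$. Hence $b_\alpha=-\frac34$.

\subsubsection{Short roots}
Take $\alpha=e_4$ in the usual coordinates. The doublets of $U$ are the vertices $\frac12(\pm1,\pm1,\pm1)$ of a cube, and together they form the spin representation of $\so_9$. In $\frg$, the $\frt_\alpha$-weights $\pm e_i\pm e_j$ are singlets, while the weight spaces of $\pm e_i$ are adjoint $\frs_\alpha$-modules. The independent ordered triples are $48$ equilateral triangles and $144$ right triangles lying in faces. All have Gram determinant $\frac14$.

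For an equilateral triangle, \eqref{eq:triangle} applies with $m=1$, so $c_\mu=-\frac14$.

For a right triangle, we may assume by symmetry that $\mu_1-\mu_2=e_1$ and $\mu_2-\mu_3=e_2$. By $\frs_\alpha$-equivariance, $\frg_{e_1}$ and $\frg_{e_2}$ act between doublets through multiples of the Pauli matrices $\sigma_k$. Likewise, the bracket $\frg_{-e_1}\ot\frg_{-e_2}\to\frg_{-e_1-e_2}$ is a multiple of the invariant pairing. So for some constant $c$,
\[
\Theta_\mu=c\sum_{k=1}^3\tr_{\CC^2}(g_1\sigma_kg_2\sigma_kg_3).
\]
For $g_i=\diag(z_i,z_i^{-1})$, the coefficient of $z_1z_2^{-1}z_3$ is $2c$. This coefficient is the contribution to $\Theta$ of the three $\frt$-weights $\mu_1+\frac12e_4$, $\mu_2-\frac12e_4$, $\mu_3+\frac12e_4$. Their weight lines span the standard representation of an $\fsl_3$ with long roots. The computation in \ref{sss:tetra} therefore gives $2c=-1$. Since $\sum\sigma_k\xi\sigma_k=-\xi$ for traceless $\xi$, the trilinear term of $\Theta_\mu$ is $\frac12\tr(\xi_1\xi_2\xi_3)$. So $c_\mu=\frac18$, and
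\[
b_\alpha=\tfrac14\Big(-\tfrac{48}4+\tfrac{144}8\Big)=\tfrac32\ne-\tfrac34 .
\]
This proves Theorem~\ref{thm:exc} for $F_4$.

\subsection{Type $E_8$}

Let $U=\frg$ and let $Q$ be the root lattice. Choose $w\in W$ with $w^2=-1$; such elements exist in $W(D_8)$. Then $Q$ is a free $\ZZ[i]$-module of rank $4$. Let $z_1,\dots,z_4\in\frt^*=\frt$ be the complex coordinates in a basis of this module, and put
\[
D=z_1\wedge z_2\wedge z_3\wedge z_4 .
\]
The $z_j$ span an eigenspace of $w$, which is isotropic. For $v\in\frt$, the contraction $\iota_vD$ is a decomposable element of $\Lambda^3(v^\perp)$. Since $\delta_\alpha\nu_5$ is a quartic function of $x_1\wedge x_2\wedge x_3$, we can define
\[
\Phi=\sum_\alpha(\delta_\alpha\nu_5)(\iota_\alpha D).
\]

\subsubsection{If $\nu_5\in I$, then $\Phi=0$}
By Lemma~\ref{l:ideal}(1), $\Phi=\frac12\sum_\alpha f(\alpha)$, where $f(v)=T(v,\iota_vD)$. This is a sextic lying in $J^4$, where $J$ is the ideal $(z_1,\dots,z_4)$. The two lowest degrees of $W$ are $2$ and $8$, so the tensor $\sum_\alpha\alpha^6$ is $\mathrm O(\frt)$-invariant. Hence $\sum_\alpha f(\alpha)$ is a multiple of $\nabla^6f$, where $\nabla^2$ is the Laplacian. By isotropy, $\nabla^2J^n\subset J^{n-1}$. So the constant $\nabla^6f$ lies in $J$ and is zero.

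\subsubsection{A formula for $\Phi$}
Under $\frs_\alpha\oplus\mathfrak e_7$, the doublets of $U$ form $\CC^2\ot\CC^{56}$. They are the vectors $\gamma-\frac12\alpha$, where $\gamma$ is a root with $\ip{\gamma,\alpha}=1$. The difference of two distinct doublets is a $\frt_\alpha$-weight of $\frg$ exactly when $\ip{\gamma,\gamma'}=1$, and it is then a root of $\mathfrak e_7$. As $\CC^{56}$ is minuscule, \eqref{eq:triangle} applies to every contributing triple and gives $c_\mu=-\frac12$. By Lemma~\ref{l:test},
\[
\Phi=-\frac\kappa2\sum D(\alpha,\gamma_1,\gamma_2,\gamma_3)^4 .
\]
The sum runs over quadruples of roots whose pairwise products all equal $1$. Each quadruple is a basis of a sublattice $L\cong A_4$, and $D(L)$ is well defined up to sign. The sum is a Fourier coefficient of the harmonic theta series that gives Schottky's modular form. The next lemma shows directly that it is nonzero, and so proves Theorem~\ref{thm:exc} for $E_8$.

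\begin{lemma}
For any sublattice $L\cong A_4$ of $Q$, the mean of $\operatorname{Re}D(gL)^4$ over $g\in W$ is $-20/21$.
\end{lemma}

\begin{proof}
Put $n(L)=|D(L)|^2$, the norm of a Gaussian integer. Since $Q$ is unimodular, the Hermitian form with real part $\ip{\ ,\ }$ has determinant $1$ on $Q$. So $n(L)$ is the determinant of this Hermitian form on a basis of $L$. Let $\pm ia,\pm ib$, with $1\ge a\ge b\ge0$, be the eigenvalues of the skew form $\ip{u,wv}$ on the Euclidean space $L_\RR$. As $L$ has determinant $5$,
\[
n(L)=5(1-a^2)(1-b^2).
\]
If the skew form is nonzero, it takes a nonzero integer value on two roots of $L$. Then $a\ge\frac12$ and $n(L)<4$. So $n(L)$ is $0$, $1$, $2$ or $5$, and $\operatorname{Re}D(L)^4$ is accordingly $0$, $1$, $-4$ or $-7$. In all four cases,
\[
\operatorname{Re}D(L)^4=3\cdot\mathbf 1_{n(L)\text{ odd}}-2n(L).
\]

Exterior powers of the reflection representation are irreducible. The space $\Lambda^4\frt$ has dimension $70$, and $D$ has Hermitian square norm $16$. By Schur orthogonality, the mean of $n(gL)$ is $5\cdot16/70=8/7$.

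Next consider $Q/2Q$ with the quadratic form $|v|^2/2$. It has $135$ nonzero singular vectors, which $W$ permutes transitively. The subspace $M=(1+w)Q/2Q$ is totally singular and contains $15$ of them. The space $L/2L$ embeds in $Q/2Q$, because $5$ is odd. The integer $n(L)$ is even exactly when $L/2L$ meets $M$ nontrivially. Now $L/2L$ has five nonzero singular vectors, and the sum of any two is nonsingular. So at most one of them lies in $M$. Thus $n(gL)$ is even with probability $5\cdot15/135=5/9$. The required mean is $3\cdot\frac49-2\cdot\frac87=-\frac{20}{21}$.
\end{proof}

\subsection{Type $E_6$}

Here $d=4$ and $p=3$. We first check the hypothesis of Lemma~\ref{l:ideal}(2).

\begin{lemma}\label{l:E6}
In type $E_6$ we have $\big((\Lambda^2\frt)^{\ot3}\ot\frt\big)^W=0$.
\end{lemma}

\begin{proof}
From the list of conjugacy classes in \cite{Car}, the nonzero traces of the $51840$ elements of $W$ on $\frt$ are distributed as follows.
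\[
\begin{array}{c|cccccccc}
\text{trace}&6&4&3&2&1&-1&-2&-3\\ \hline
\text{number}&1&36&240&2430&13104&11664&3465&80
\end{array}
\]
Averaging seventh powers gives $\dim(\frt^{\ot7})^W=1088640/51840=21$.

Let $f_5$ be the symmetric invariant tensor of rank $5$. It is traceless, because $W$ has no cubic invariant. Placing the invariant form in two of the seven slots and $f_5$ in the others gives $21$ invariant tensors. Their Gram matrix is $|f_5|^2(4+B^tB)$, where $B$ is the vertex-edge incidence matrix of the complete graph on seven vertices. So they form a basis of $(\frt^{\ot7})^W$. Each is symmetric in at least one of the pairs of slots $(1,2)$, $(3,4)$, $(5,6)$, and the lemma follows.
\end{proof}

\subsubsection{The test function}
Let $U$ be a $27$-dimensional representation. Under $\frs_\alpha\oplus\fsl_6$,
\[
U=\CC^2\ot\CC^6\ \oplus\ \Lambda^2(\CC^6)^* .
\]
The doublets are $\e_1,\dots,\e_6$, with $\sum\e_i=0$, and the singlets are the $-\e_i-\e_j$. The invariant cubic form has two parts. One pairs two doublets $\e_i,\e_j$ with the singlet $-\e_i-\e_j$, using the symplectic form on $\CC^2$. The other is the Pfaffian of the singlets. The invariant tensor in $\Sym^3U$ has the same shape.

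Place a copy of $U$ in each cell of a $3\times3$ array, and put the invariant tensor in each column. Act by $g_1,g_2,g_3,g_4$ on the cells $(1,1),(1,2),(2,2),(2,1)$. Then contract each row with the cubic form. This defines $\Theta\in\cO(G^4)^G$.

Let $\mu$ be independent with $c_\mu\ne0$, so that at least three $\mu_i$ are doublets. Suppose the fourth is a singlet. It shares a row with a doublet $\e_i$ and a column with another doublet $\e_j$, so it equals $-\e_i-\e_j$. This contradicts independence. Hence $\mu$ consists of four distinct doublets.

For $\mu=(\e_1,\e_2,\e_3,\e_4)$, the weights in the array are forced to be
\[
\begin{pmatrix}\e_1&\e_2&-\e_1-\e_2\\ \e_4&\e_3&-\e_3-\e_4\\ -\e_1-\e_4&-\e_2-\e_3&-\e_5-\e_6\end{pmatrix}.
\]
The last row and column give nonzero coefficients of the Pfaffian. The other rows and columns contract four copies of $\CC^2$ in a cycle. So
\[
\Theta_\mu=c\,\tr_{\CC^2}(g_1^{-1}g_2g_3^{-1}g_4),\qquad c\ne0 .
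\]
By $\mathrm{SL}_6$-invariance, the same formula holds for any four distinct doublets, with the same $c$. The trilinear terms with indices $234$, $134$, $124$, $123$ have signs $-,+,-,+$. Thus $c_{\mu,l}=c/2$ for every $l$.

\subsubsection{End of the proof of Theorem~\ref{thm:exc}}
Identify $\frt_\alpha$ with the vectors in $\CC^6$ of coordinate sum zero. Let $x_1,\dots,x_4$ be a basis of the orthogonal complement of $n=(1,-1,0,0,0,0)$ in $\frt_\alpha$. Suppose $\mu$ omits $\e_i$ and $\e_j$. Then $\sum\mu_l=-\e_i-\e_j$. By the identity between complementary minors, $\Delta_\mu(x)^2$ is a fixed nonzero multiple of $(n_i-n_j)^2$. By Lemma~\ref{l:test}, $\delta_\alpha\nu_3(x)$ is therefore a nonzero multiple of
\[
\sum_{i<j}(n_i-n_j)^2(y_i+y_j)=6\sum_in_i^2y_i=12y_1 .
\]
So $\delta_\alpha\nu_3\ne0$.

Let $\theta$ be a Chevalley involution, acting by $-1$ on $\frt$, and put $\nu=\nu_3-\theta^*\nu_3$. Since $\nu_3$ has even degree, $\nu$ vanishes on $\frt^4$. The involution $\theta$ preserves $\frs_\alpha$ and its cubic form, while $\delta_\alpha\nu_3$ has odd degree in $x$. So $\delta_\alpha\nu=2\delta_\alpha\nu_3\ne0$. By Lemmas~\ref{l:ideal}(2) and~\ref{l:E6}, $\nu\notin I$. Hence $\nu$ is a nonzero nilpotent of $R_4(\mathfrak e_6)$. \qed

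\section{Functions on commuting schemes}

We now deduce the theorems of the introduction. By Lemma~\ref{l:elem}(2), non-reducedness need only be shown for the least $d$ claimed.

\subsection{Lie algebras}\label{ss:lie}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
The isomorphisms for $d\le2$ and in types $A$ and $C$ were recalled in the introduction. The others are given by Theorem~\ref{thm:orth}.

Theorem~\ref{thm:abelian} gives nilpotents for the pairs (type, $d$) equal to $(G_2,3)$, $(B_3,4)$ and $(D_4,5)$. Theorem~\ref{thm:orth} gives $(D_7,4)$. Theorem~\ref{thm:exc} gives $(F_4,3)$, $(E_8,3)$ and $(E_6,4)$. The remaining entries follow from Corollary~\ref{c:slice}(1), applied to the Levi factors $B_3\subset B_n$, $D_4\subset D_5,D_6$, $D_7\subset D_n$ and $E_6\subset E_7$.
\end{proof}

\subsection{From Lie algebras to groups}\label{ss:group}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
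\emph{Normality.} We apply Corollary~\ref{c:slice}(3) together with Theorem~\ref{thm:lie}. For $d\le2$ there is nothing more to check.

Let $G$ be classical, and let $s$ be a commuting tuple of semisimple elements. Lift the images of the $s_i$ in the adjoint group to $\mathrm{SL}_N$, $\mathrm{SO}_N$ or $\mathrm{Sp}_N$. The lifts generate a group with reductive Zariski closure. Decompose $\CC^N=\bigoplus E_j\ot\CC^{m_j}$ into isotypic components for this group. Up to its center, $\frg^s$ is a product of algebras $\fsl_m$, $\so_m$ and $\mathfrak{sp}_m$ acting on the multiplicity spaces. This settles $d\le3$, for any isogeny type.

In type $A$, only factors $\fsl_m$ occur. In type $C_n$, a factor $\so_{m_j}$ requires $E_j$ to be symplectic, so $m_j\le n$. For $n\le6$ all simple factors are thus of type $A$ or $C$. This gives normality for all $d$ in these cases.

In type $D_4$, the centralizer of a noncentral semisimple element has dimension at most $16$. So either $\frg^s=\so_8$, or $\frg^s$ has no factor $\so_m$ with $m\ge7$. This gives normality for $d\le4$.

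\emph{Non-reducedness.} For $B_n$, $D_4$, $G_2$, $F_4$ and $E_8$, apply Lemma~\ref{l:slice} to the trivial tuple. In the other cases we exhibit a tuple, to be padded with identity elements, to which Corollary~\ref{c:slice}(2) applies. Let $a_m,b_m\in\mathrm{PGL}_m$ be the images of the diagonal matrix of $m$-th roots of unity and of the cyclic shift. They commute and have no common nonzero fixed vector in $\fsl_m$.

For $C_n$ with $n\ge7$, write $\CC^{2n}=\CC^2\ot\CC^n$, with the first factor symplectic and the second orthogonal. Take the elements $a_2\ot1$, $b_2\ot1$ and $1\ot\diag(1^7,(-1)^{n-7})$. They commute in the adjoint group, and their fixed algebra is $\so_7\oplus\so_{n-7}$.

For $D_n$ with $n\ge5$, take an orthogonal decomposition $\CC^{2n}=\CC^7\oplus\CC\oplus\CC\oplus\CC^{2n-9}$. The elements acting on the summands with signs $(+,-,-,+)$ and $(+,-,+,-)$ lie in $\mathrm{SO}_{2n}$. Their fixed algebra is $\so_7\oplus\so_{2n-9}$. In both of these types, the factor $\so_7$ shows that $R_4(G)$ is not reduced.

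For $E_6$ and $E_7$, Tits' construction \cite{Tits} gives
\[
\mathfrak e_6=(\fsl_3\oplus\mathfrak g_2)\oplus(\fsl_3\ot\CC^7),\qquad
\mathfrak e_7=(\fsl_2\oplus\mathfrak f_4)\oplus(\fsl_2\ot\CC^{26}).
\]
So the adjoint groups contain $\mathrm{PGL}_3$ and $\mathrm{PGL}_2$, respectively. The pairs $(a_3,b_3)$ and $(a_2,b_2)$ have fixed algebras $\mathfrak g_2$ and $\mathfrak f_4$. Hence $R_3(G)$ is not reduced.
\end{proof}

\end{document}
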